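\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}

\title{The massless phase of compact lattice gauge theories with dynamical charged matter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Compact lattice electrodynamics in four dimensions is predicted to have a massless photon at weak coupling. For the pure gauge theory, masslessness was proved by Fr\"ohlich and Spencer. In this paper, we prove it in the presence of dynamical Wilson fermions with arbitrary positive masses. More precisely, for fixed large \(\beta\) in dimension \(m\geq4\), we show that gauge invariant correlations at distance \(R\) are at least of order \(R^{-m}\), as in Maxwell theory. The same holds for a class of small perturbations that break gauge invariance, and for the lattice electroweak and Georgi--Glashow models with heavy vector bosons.
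\end{abstract}

\section{Introduction}

Compact \(U(1)\) lattice gauge theory, coupled to fermions, is Wilson's discretization of quantum electrodynamics. Without the fermions, the model is known to have a massless Coulomb phase in four dimensions~\cite{guth,fs}. This phase is expected to survive when massive charged matter is added~\cite{fradkin,hof}, and even when gauge invariance is weakly broken~\cite{fnn,hw}. The difficulty is that electric charges and magnetic monopoles are then present together. Integrating out the matter gives a non-local action which is in general not ferromagnetic, so neither a positive dual measure nor correlation inequalities are available. In this paper, we prove masslessness for three such families of models.

Let \(m\geq4\), \(\Lambda_N=(\Z/2N\Z)^m\), and \(\T=\mathbb R/2\pi\Z\). Let \(\theta\) denote a \(\T\)-valued 1-form, and let \(\tau_x\) denote translation by \(x\). A function of \(\theta\) is \emph{gauge invariant} if it is unchanged by all maps \(\theta\mapsto\theta+d\lambda\). In each model below, \(\mu_N\) is the probability measure whose density with respect to product Haar measure is proportional to the given weight.

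\begin{enumerate}[label=(\Alph*),leftmargin=*]
\item \emph{Compact QED.} Let \(\Gamma_1,\dots,\Gamma_{m+1}\) be anticommuting Hermitian matrices with \(\Gamma_j^2=1\). On antiperiodic spinor fields, let \((T_j\psi)(x)=e^{i\theta(x,x+e_j)}\psi(x+e_j)\). The Wilson--Dirac operator with mass \(M\) is
\[
D_M(\theta)\coloneqq M+m-\mathcal S,\qquad
\mathcal S\coloneqq\sum_{j=1}^m\Bigl(\frac{1-\Gamma_j}2\,T_j+\frac{1+\Gamma_j}2\,T_j^*\Bigr).
\]
Given finitely many masses \(M_i>0\) and charges \(n_i\in\Z\), the weight is
\[
e^{\beta\sum_p\cos d\theta(p)}\prod_i\det D_{M_i}(n_i\theta).
\]
The determinants are positive, see Section~\ref{sec: matter}.

\item \emph{Broken gauge invariance.} Let \(\Phi\) be a smooth real function of finitely many edges, which need not be gauge invariant. The weight is
\[
e^{\beta\sum_p\cos d\theta(p)+\kappa\sum_x\Phi(\tau_x\theta)}.
\]
We assume either that (B1) \(\Phi\) depends only on the edges of \([0,1]^m\) and is invariant under the reflections \(x_j\mapsto1-x_j\), or that (B2) the Fourier coefficients of \(\Phi\) are non-negative. The abelian lattice Higgs model satisfies (B2).

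\item \emph{Higgs models with an unbroken \(U(1)\).} Let \(G\) be a compact connected Lie group. Let \(\phi_0\) be a vector in a finite-dimensional unitary representation, and assume that its stabilizer is the image of an injective homomorphism \(\iota\colon\T\to G\). Let \(s\geq0\) be a smooth class function with \(s(g^{-1})=s(g)\) which vanishes only at \(1\), and let \(v(g)=|g\phi_0-\phi_0|^2\). In unitary gauge, edge variables \(U_e\in G\) with plaquette holonomies \(U_p\) have weight
\[
e^{-\beta\sum_ps(U_p)-\kappa\sum_ev(U_e)}.
\]
To define the electromagnetic field, we use the Peter--Weyl theorem to pick a unit vector \(\phi_1\), in some finite-dimensional unitary representation, with \(\iota(t)\phi_1=e^{it}\phi_1\). We then put \(\alpha(g)=\phi_1^*g\phi_1\) and \(\theta(e)=\arg\alpha(U_e)\). The adjoint representation of \(SU(2)\) gives the Georgi--Glashow model. The action of \(SU(2)\times U(1)\) on \(\mathbb C^2\) gives the bosonic electroweak model, with any mixing angle.
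\end{enumerate}

We write \((\cdot,\cdot)\) for the \(\ell^2\) inner product of forms on \(\Z^m\), and \(\Pi\) for the orthogonal projection onto the closure of the set of 2-forms \(dh\) with \(h\) finitely supported. Thus \(\beta^{-1}\Pi\) is the covariance of the field strength in free lattice Maxwell theory. For a cell \(q\), we let \(|q|\) be the \(\ell^\infty\) norm of its base point, that is, of its smallest vertex. We let \(p_x\) be the plaquette based at \(x\) and spanned by \(e_1,e_2\). Finally, we put
\[
\langle X;Y\rangle\coloneqq\E\bigl[\operatorname{Cov}(X,Y\mid\mathcal J)\bigr],
\]
where \(\mathcal J\) is either the trivial \(\sigma\)-field or the tail \(\sigma\)-field of \(d\theta\). Our results hold for both choices. The second choice shows that the slow decay is not caused by a mixture of phases.

\begin{theorem}\label{theorem: main}
Let \(m\geq4\) and fix one of the models above. There are \(\beta_0,\kappa_0,K_0>0\) such that the following holds. Let \(\beta\geq\beta_0\). In (B), let \(0\leq\kappa\leq\kappa_0\), and in (C), let \(\kappa\geq K_0\beta\). Then, for every weak limit point \(\mu\) of \((\mu_N)\), there are \(c,C>0\) and random 2-forms \(F\) and \(H\) with the following properties. Both are translation covariant functions of \(d\theta\), we have \(dF=0\), and \(F(p)\) and \(H(p)\) are within \(Ce^{-cr}\), in \(L^2(\mu)\), of functions of the plaquettes within distance \(r\) of \(p\). Moreover:
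\begin{enumerate}[label=(\roman*)]
\item For every finitely supported 2-form \(f\), we have \(\langle(F,f);(F,f)\rangle\geq c\|\Pi f\|^2\). In addition, \(\sum_q|\langle F(p_0);F(q)\rangle|=\infty\).
\item For all sufficiently large integers \(R\),
\[
\sum_{|p|=0}\ \sum_{R<|q|<2R}\bigl|\langle F(p);H(q)\rangle\bigr|\geq\frac1{11}.
\]
\item For all sufficiently large integers \(R\), there are gauge invariant observables \(X\) and \(Y\), supported in boxes of side at most \(C\log R\) at distance at least \(R/2\) from each other, such that \(\|X\|_2+\|Y\|_\infty\leq C\), \(\|X\|_\infty\leq C(\log R)^m\), and
\[
|\langle X;Y\rangle|\geq cR^{-m}.
\]
In particular, \(\mu\) has no mass gap.
\end{enumerate}
\end{theorem}

Part (iii) rules out the bound \(\|X\|_2\|Y\|_2e^{-cR}\) that a gap of the transfer matrix would give. It also rules out exponential clustering with a prefactor that is exponential in the sizes of the supports. The field \(F(p)\) equals the plaquette angle outside an event whose probability is exponentially small in \(\beta\). The field \(H\) is the field strength corrected by the polarization of the matter.

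The proof goes through the following criterion, which needs neither a small parameter nor reflection symmetry. Admissible actions and defects are defined in Section~\ref{sec: notation}.

\begin{theorem}\label{theorem: criterion}
Let \(m\geq4\), and let \(\nu\) be a translation invariant Gibbs measure for an admissible action. Assume that there are \(\eta,b>0\) such that, for all \(\ell\geq0\),
\begin{equation}\label{eq: dilute}
\nu(\text{the origin lies in a defect cluster of diameter at least }\ell)\leq\eta e^{-b\ell}.
\end{equation}
Then there are fields \(F\) and \(H\) as in Theorem~\ref{theorem: main} that satisfy (ii) and (iii). They also satisfy (i) if \(\eta\) is smaller than a constant depending only on \(m\) and \(b\).
\end{theorem}

Our starting point is the strategy used by Forsstr\"om~\cite{oz} in the free phase of the \(\Z_2\) lattice Higgs model. There, a high temperature expansion turns the matter into Wilson loops, and the vortices are then handled as a dilute gas. For \(U(1)\), the remaining gauge field is massless, so we do not expand it. Instead, we fill both the matter loops and the monopole loops with surfaces. The first filling gives \(H\), which satisfies an exact Ward identity. The second gives \(F\), which satisfies an exact Bianchi identity. We then show that no rapidly decaying correlation function is compatible with both identities.

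We point out three things that we do not prove. We do not identify a scaling limit, and our lower bounds concern \(F\) and \(H\) rather than the bare plaquette variable. In (C), we do not treat small values of \(\kappa/\beta\). For a general smooth local \(\Phi\) in (B), we prove admissibility, but we obtain~\eqref{eq: dilute} only under (B1) or (B2).

\subsection{Related papers}

For pure \(U(1)\) theory, deconfinement is due to Guth~\cite{guth}, and masslessness to Fr\"ohlich and Spencer~\cite{fs}. Garban and Sep\'ulveda~\cite{gs} refined the Wilson loop estimates and asked about extensions to theories with matter. For the non-compact action, which has no monopoles, results on masslessness in the presence of matter appear in~\cite{bs,dh}, see also the review~\cite{bn}.

For the compact action with a scalar Higgs field, the Marcu--Fredenhagen ratio is known to vanish when \(\beta\) is large and \(\kappa\) is small, see~\cite{barata,f2026} and the references there. This does not imply masslessness, since the ratio also vanishes in the massive free phase of the \(\Z_2\) model~\cite{f2024}. The scalar model is ferromagnetic and can be compared with the pure theory by correlation inequalities, so our main contributions are the cases (A), (B1), and (C). To our knowledge, masslessness has not been proved before in these cases. The results of~\cite{os,chatterjee,ryz} on the non-abelian Higgs regime concern complete symmetry breaking, where no photon remains.

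Several of our ingredients are known. The principle that two conservation laws with a mixed anomaly force a massless mode comes from physics. Delacr\'etaz, Hofman, and Mathys~\cite{dhm} derive it assuming Lorentz invariance and the existence of the two currents. Lemma~\ref{lemma: key} is a lattice counterpart of their argument, and most of our work consists of constructing the currents. Averaging a perturbation over gauge orbits goes back to~\cite{fnn}, the monopole current to~\cite{dt}, and the filling of current loops to~\cite{fs}. The proof of (i) is a Mermin--Wagner type argument. Lemma~\ref{lemma: rp} is a form of L\"uscher's positivity theorem~\cite{luscher}.

\subsection{Structure of paper}

Section~\ref{sec: background} contains notation and three standard tools. In Section~\ref{sec: bounds}, we verify the hypotheses of Theorem~\ref{theorem: criterion} for our models. Both theorems are proved in Section~\ref{sec: proof}.

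\section{Background}\label{sec: background}

\subsection{Notation}\label{sec: notation}

We let \(B_r=[-r,r]^m\cap\Z^m\). Distances between cells are \(\ell^\infty\) distances between their base points, and sums run over positively oriented cells. The constants \(c,C>0\) may change from line to line, but never depend on \(N\).

\subsubsection{Discrete exterior calculus}

We identify real forms with real chains, so that the boundary operator \(\partial\) is the adjoint of \(d\). A \emph{cycle} is a chain \(z\) with \(\partial z=0\).

\begin{lemma}\label{lemma: filling}
Let \(B\) be a box and \(1\leq k\leq m-1\). There is a linear map \(I_B\) from \(k\)-cycles in \(B\) to \((k+1)\)-chains in \(B\) such that \(\partial I_Bz=z\) and \(\|I_Bz\|_\infty\leq m\|z\|_1\). These maps commute with translations.
\end{lemma}

\begin{proof}
Let \(\pi_j\) project cells onto the face of \(B\) where \(x_j\) is smallest, and let \(h_j\) map a cell to the oriented prism between the cell and its projection. Both maps send cells that extend in direction \(j\) to zero. Then \(\pi_j\) commutes with \(\partial\), and \(1-\pi_j=\partial h_j+h_j\partial\). Further, \(\|\pi_jz\|_1\leq\|z\|_1\) and \(\|h_jz\|_\infty\leq\|z\|_1\). Since \(k\geq1\), we have \(\pi_m\cdots\pi_1z=0\). Hence we can take \(I_B=\sum_jh_j\pi_{j-1}\cdots\pi_1\).
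\end{proof}

A finitely supported 3-form \(J\) with \(dJ=0\) is an \((m-3)\)-cycle on the dual lattice. We apply Lemma~\ref{lemma: filling} in the smallest dual box containing this cycle. This is the only step that requires \(m\geq4\). It gives a 2-form \(\zeta_J\), depending covariantly on \(J\), such that
\begin{equation}\label{eq: zeta}
d\zeta_J=J,\qquad\|\zeta_J\|_\infty\leq m\|J\|_1.
\end{equation}
If the support of \(J\) has diameter \(\ell\) and \(\zeta_J(p)\neq0\), then every cell in this support is within distance \(\ell+1\) of \(p\).

\subsubsection{Admissible actions}

Let \(\|V\|_{C^2}\) be the largest supremum norm among \(V\) and its partial derivatives of order at most two. An \emph{admissible action} is a formal sum
\begin{equation}\label{eq: action}
S(\theta)=\beta\sum_ps_0(d\theta(p))-\sum_{x\in\Z^m}\sum_{r\geq1}V_r(\tau_x\theta),
\end{equation}
where \(s_0\colon\T\to\mathbb R\) is smooth, \(V_r\) is a real gauge invariant \(C^2\) function of the edges in \(B_r\), and \(\|V_r\|_{C^2}\leq Ae^{-ar}\) for some \(A,a>0\). We say that \(\nu\) is a \emph{Gibbs measure} for \(S\) if
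\begin{equation}\label{eq: gibbs}
\E\bigl[f(\theta+h)\bigr]=\E\bigl[f(\theta)\,e^{S(\theta)-S(\theta-h)}\bigr]
\end{equation}
for all bounded measurable \(f\) and all finitely supported real 1-forms \(h\). This is a way of writing the DLR equations.

\subsubsection{Defects}

A plaquette \(p\) is \emph{bad} if \(d\theta(p)\) has no representative in \((-\pi/4,\pi/4)\). A site \(x\) is a \emph{defect} if the cube \(x+[0,1]^m\) contains a bad plaquette. A \emph{defect cluster} is a connected component of the set of defects, where sites at distance one are adjacent.

\subsection{The cluster expansion}

Fix \(r_0\geq1\), and call two sites neighbors if their distance is at most \(2r_0\). A \emph{polymer} is a finite set of sites that is connected in this sense. Two polymers are compatible if their distance exceeds \(2r_0\). For a cluster \(\mathcal C\) of polymers, let \(U(\mathcal C)\) be its Ursell coefficient, and let \(\|\mathcal C\|\) be the sum of the sizes of its polymers.

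\begin{proposition}[\cite{kp}]\label{prop: kp}
There is \(\varepsilon_0=\varepsilon_0(m,r_0)>0\) such that \(\sum_{\mathcal C\ni x}|U(\mathcal C)|\varepsilon_0^{\|\mathcal C\|}\leq1\) for every site \(x\). If \(|z_X|\leq\varepsilon_0^{|X|}\) for all polymers \(X\subseteq\Lambda_N\), then the sum of \(\prod z_X\) over all compatible families equals \(\exp\sum_{\mathcal C}U(\mathcal C)\prod_{X\in\mathcal C}z_X\).
\end{proposition}

\subsection{Dobrushin's comparison theorem}

Consider finitely many \(G\)-valued edge variables whose single-edge conditional laws have bounded range. Assume that the conditional law at \(e\) is \(c_{ee'}\)-Lipschitz in the variable at \(e'\), with respect to the 1-Wasserstein distance. \emph{Dobrushin's condition} is that \(\sum_{e'}c_{ee'}\leq1/2\) for all \(e\).

\begin{proposition}[\cite{dobrushin,follmer}]\label{prop: dobrushin}
Assume that two such measures satisfy Dobrushin's condition and have the same conditional laws at all edges within distance \(r\) of \(x\). If \(f\) is a Lipschitz function of the edges in \(x+[0,1]^m\), then its two expectations differ by at most \(C\Lip(f)e^{-cr}\). The constants depend only on \(m\), \(G\), and the range.
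\end{proposition}

\subsection{The chessboard estimate}

Let \(\vartheta\) be the reflection of \(\Lambda_N\) in a pair of planes \(x_j=t\), \(x_j=t+N\), where \(t\in\Z\). A measure is \emph{reflection positive} if, for each such \(\vartheta\), it is invariant under \(\vartheta\) and \(\E[f\cdot\overline{f\circ\vartheta}]\geq0\) for all bounded \(f\) that depend only on the edges in one closed half of \(\Lambda_N\). By conditioning on the edges in the two planes, one sees that this holds if the weight has the form
\begin{equation}\label{eq: cone}
\sum_if_i\cdot\overline{f_i\circ\vartheta}
\end{equation}
for such functions \(f_i\). Note that this form is preserved by products.

\begin{proposition}[\cite{fils}]\label{prop: chessboard}
Let \(\mu_N\) be reflection positive. Let \(E_0\) be an event that depends on the edges of \([0,1]^m\) and is invariant under the reflections of this cube, and let \(E_x\) be its translates. Then, for all \(X\subseteq\Lambda_N\),
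\[
\mu_N\Bigl(\bigcap_{x\in X}E_x\Bigr)\leq\mu_N\Bigl(\bigcap_{x\in\Lambda_N}E_x\Bigr)^{|X|/|\Lambda_N|}.
\]
\end{proposition}

\section{Useful expansions and upper bounds}\label{sec: bounds}

In this section, we assume that \(\beta\geq1\). Constants do not depend on \(\beta\) or \(\kappa\) unless this is indicated.

Let \(\nu_N=\mu_N\) in (A), let \(\nu_N\) be the average of \(\mu_N\) over all gauge transformations in (B), and let \(\nu_N\) be the law of \(\theta\) in (C). If \(\mu_N\to\mu\) along a subsequence, then \(\nu_N\) converges along this subsequence to a translation invariant measure \(\nu\), and \(d\theta\) has the same law under \(\nu\) as under \(\mu\). In (C), this uses that the local marginals of \(\mu_N\) have densities that are bounded uniformly in \(N\), and that the zero set of the analytic function \(\alpha\) is a null set. It is therefore enough to study \(\nu\).

\subsection{Integrating out the matter}\label{sec: matter}

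Let \(s_0=1-\cos\) in (A) and (B), and let \(s_0=s\circ\iota\) in (C).

\begin{proposition}\label{prop: effective}
If \(\kappa_0\) is small enough and \(K_0\) is large enough, then \(\nu\) is a Gibbs measure for an admissible action. Moreover, the density of \(\nu_N\) is proportional to \(\exp(-\beta\sum_ps_0(d\theta(p))+V^N(\theta))\), where
\begin{equation}\label{eq: stability}
|V^N|\leq C|\Lambda_N|\ \text{ in (A) and (B)},\qquad|V^N|\leq C(1+\beta/K_0)|\Lambda_N|\ \text{ in (C)}.
\end{equation}
\end{proposition}

In each case, we construct functions \(V_r\) such that, for fixed \(h\), the difference \(V^N(\theta)-V^N(\theta-h)\) converges uniformly to the corresponding difference of \(\sum_{x,r}V_r\circ\tau_x\). Since the analogue of~\eqref{eq: gibbs} for \(\nu_N\) is a change of variables, this gives~\eqref{eq: gibbs} for continuous local \(f\), and hence for all bounded measurable \(f\).

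\begin{proof}[Proof in case (A)]
It suffices to treat one determinant. Each of the \(m\) summands of \(\mathcal S\) is unitary, so \(\|\mathcal S\|\leq m\). Hence, for every \(M>0\), the high temperature expansion in the hopping term converges, and \(\det D_M\) is a positive constant times \(e^{V^N}\), where
\[
V^N=-\sum_{x\in\Lambda_N}\sum_{r\geq1}\frac{\tr\mathcal S^r(x,x)}{r(M+m)^r}.
\]
Here \(\tr\) is the trace over spin. These traces are real since \(\Gamma_{m+1}\mathcal S\Gamma_{m+1}=\mathcal S^*\), and thus \(\det D_M>0\).

On \(\Z^m\), let \(V_r=-r^{-1}(M+m)^{-r}\tr\mathcal S^r(0,0)\). This is a linear combination of Wilson loops of length \(r\) through the origin, so it is gauge invariant and depends only on \(B_r\). The first and second partial derivatives of \(\mathcal S\) have bounded operator norm, and therefore
\[
\|V_r\|_{C^2}\leq Cr\Bigl(\frac m{M+m}\Bigr)^r.
\]
The same bound holds on \(\Lambda_N\), which gives~\eqref{eq: stability}. The terms of \(V^N\) with \(r<N\) equal \(V_r\circ\tau_x\), and the other terms sum to \(O(N^me^{-cN})\).
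\end{proof}

\begin{proof}[Proof in case (B)]
Assume that \(\Phi\) depends on the edges of \(B_{r_0}\). With \(\lambda\) uniform on \(\T^{\Lambda_N}\), we have \(e^{V^N(\theta)}=\E_\lambda\prod_xe^{\kappa\Phi(\tau_x(\theta+d\lambda))}\). Expanding the product gives the polymer model with activities
\[
z_X(\theta)=\E_\lambda\prod_{x\in X}\bigl(e^{\kappa\Phi(\tau_x(\theta+d\lambda))}-1\bigr).
\]
Each \(z_X\) is gauge invariant. By the product rule, \(\|\prod_{X\in\mathcal C}z_X\|_{C^2}\leq(C\kappa)^{\|\mathcal C\|}\). Choose \(\kappa_0\) with \(C\kappa_0\leq\varepsilon_0/e\), and apply Proposition~\ref{prop: kp}. Divide the term of each cluster equally among the sites that it covers. Let \(V_{2r_0n}\) be the total that the origin receives from clusters in \(\Z^m\) with \(\|\mathcal C\|=n\), and let all other \(V_r\) vanish. Then \(V_{2r_0n}\) depends only on \(B_{2r_0n}\), and \(\|V_{2r_0n}\|_{C^2}\leq e^{-n}\). The same bound holds on \(\Lambda_N\), and the terms on \(\Lambda_N\) and \(\Z^m\) agree when \(4r_0n<N\). We conclude as in case (A).
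\end{proof}

\begin{proof}[Proof in case (C)]
Fix a bi-invariant metric on \(G\), and let \(\mathcal W=\{g\colon\alpha(g)>0\}\). The map \((t,w)\mapsto\iota(t)w\) is a diffeomorphism from \(\T\times\mathcal W\) onto \(\{\alpha\neq0\}\). Under Haar measure, \(t\) is uniform and independent of \(w\), and the law \(\varpi\) of \(w\) has a smooth positive density on \(\mathcal W\). We claim that
\begin{equation}\label{eq: pinning}
v(w)\geq c\dist(w,1)^2,\qquad w\in\mathcal W.
\end{equation}
Indeed, \(G/\iota(\T)\) embeds as the orbit of \(\phi_0\), so \(w=\iota(t)g\) for some \(g\) with \(\dist(g,1)\leq C\sqrt{v(w)}\). Since \(e^{it}\alpha(g)>0\) and \(\alpha(1)=1\), we also have \(|t|\leq C\sqrt{v(w)}\), and~\eqref{eq: pinning} follows.

For positively oriented edges, write \(U_e=\iota(\theta(e))w_e\), and note that \(v(U_e)=v(w_e)\). Let \(\E_w\) be the expectation under which the \(w_e\) are independent with law proportional to \(e^{-\kappa v}\varpi\). For a finite set \(X\) of sites, define
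\[
\Psi_x\coloneqq-\beta\!\!\sum_{p\text{ based at }x}\!\!\bigl(s(U_p)-s_0(d\theta(p))\bigr),\qquad f_X(\theta)\coloneqq\log\E_w\exp\sum_{x\in X}\Psi_x.
\]
Then \(V^N=f_{\Lambda_N}\). A gauge transformation with values in \(\iota(\T)\) maps \(\theta\) to \(\theta+d\lambda\) and conjugates each \(w_e\) by an element of \(\iota(\T)\). It preserves \(\Psi_x\) and the law of \(w\), so \(f_X\) is gauge invariant.

Since \(\Psi_x=0\) when \(w\equiv1\), it follows from~\eqref{eq: pinning} that
\[
\sum_x|\Psi_x|\leq C\beta\sum_e\sqrt{v(w_e)}\leq\sum_e\bigl(\kappa v(w_e)/2+C\beta^2/\kappa\bigr).
\]
Further, \(\int e^{-\kappa v}d\varpi\) is of order \(\kappa^{-(\dim\mathcal W)/2}\), and hence \(\E_we^{\kappa v(w_e)/2}\leq C\). This gives the upper bound on \(V^N\) in~\eqref{eq: stability}, and Jensen's inequality gives the lower bound.

Next, we verify Dobrushin's condition for the law of \(w\) tilted by \(\exp\sum_{x\in X}\Psi_x\), uniformly in \(X\) and \(\theta\). Each single-edge conditional law is proportional to \(e^{-\kappa\tilde v}\varpi\), where \(\tilde v-v\) has \(C^2\) norm at most \(C/K_0\) on \(G\). By~\eqref{eq: pinning}, if \(K_0\) is large, then \(\tilde v\) is uniformly convex in a fixed chart of \(\mathcal W\) around \(1\), and exceeds its minimum by a fixed amount outside this chart. Thus \(\tilde v\) has a unique minimizer \(w_*\), and \(\tilde v(w)-\tilde v(w_*)\) is comparable to \(\dist(w,w_*)^2\). It follows that \(\dist(w,w_*)^2\) has conditional mean at most \(C/\kappa\). Two Lipschitz functions \(f,f'\) of \(w_e\) therefore have conditional covariance at most \(C\Lip(f)\Lip(f')/\kappa\) in absolute value. Now move a neighboring variable along a geodesic of \(G\) at unit speed. The derivative of the conditional mean of \(f\) is the covariance of \(f\) with a \(C\beta\)-Lipschitz function. Hence \(c_{ee'}\leq C\beta/\kappa\leq C/K_0\), and Dobrushin's condition holds for large \(K_0\).

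For \(x\notin X\), the increment \(\Delta_x(X)\coloneqq f_{X\cup\{x\}}-f_X\) is the logarithm of the tilted mean of \(e^{\Psi_x}\). By Proposition~\ref{prop: dobrushin}, if \(X\) and \(X'\) agree within distance \(r\) of \(x\), then
\begin{equation}\label{eq: increments}
|\Delta_x(X)-\Delta_x(X')|\leq C_\beta e^{-cr}.
\end{equation}
Let \(X_r\) be the set of sites in \(B_r\) that precede the origin lexicographically. Put \(V_1=\Delta_0(\emptyset)\), and \(V_{r+1}=\Delta_0(X_r)-\Delta_0(X_{r-1})\) for \(r\geq1\). Then \(V_r\) is gauge invariant, depends only on \(B_r\), and has exponentially small supremum norm. Each \(\theta(e)\) enters boundedly many \(\Psi_x\), so the third partial derivatives of \(f_X\) are bounded uniformly in \(X\). Interpolating between these two bounds, in two variables at a time, shows that \(\|V_r\|_{C^2}\) decays exponentially.

Finally, identify \(\Lambda_N\) with \((-N,N]^m\) and order it lexicographically. Then \(V^N=\sum_x\Delta_x(\{y\colon y\prec x\})\). By~\eqref{eq: increments}, the term at a fixed \(x\) converges uniformly to \(\sum_rV_r\circ\tau_x\). Also by~\eqref{eq: increments}, it changes by at most \(C_{\beta,h}e^{-c|x|}\) when \(\theta\) is replaced by \(\theta-h\). Dominated convergence completes the proof.
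\end{proof}

\subsection{Upper bounds for defects}

\begin{lemma}\label{lemma: rp}
In (A), (B1), and (C), the measure \(\mu_N\) is reflection positive.
\end{lemma}

\begin{proof}
Every edge, plaquette, and unit cube lies in one of the two closed halves. After splitting the terms that lie in the planes equally, all factors except the determinants thus have the form~\eqref{eq: cone}. We show that \(\det D_M\) also has this form. We may assume that the planes are \(x_1=0\) and \(x_1=N\).

Let \(\psi_t^\pm\) be the components of \(\psi\) on the slice \(x_1=t\) in the two eigenspaces of \(\Gamma_1\). Let \(\omega_t\) be the diagonal unitary matrix of phases on the edges from slice \(t\) to slice \(t+1\). On slice \(t\), the operator \(\mathsf b_t=M+m-\frac12\sum_{j\geq2}(T_j+T_j^*)\) is positive definite. The operator \(\frac12\sum_{j\geq2}\Gamma_j(T_j-T_j^*)\) is anti-Hermitian and anticommutes with \(\Gamma_1\). If \(\mathsf c_t\) is its upper right block, then
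\[
(D_M\psi)_t^+=\mathsf b_t\psi_t^++\mathsf c_t\psi_t^--\omega_{t-1}^*\psi_{t-1}^+,\qquad
(D_M\psi)_t^-=\mathsf b_t\psi_t^--\mathsf c_t^*\psi_t^+-\omega_t\psi_{t+1}^-.
\]
In terms of \(y_t=(\omega_{t-1}^*\psi_{t-1}^+,\psi_t^-)\), this reads \(-\Gamma_1(D_M\psi)_t=Q_t(y_t-A_t\omega_ty_{t+1})\), where
\[
Q_t=\begin{pmatrix}1&-\mathsf c_t\\0&\mathsf b_t\end{pmatrix},\qquad
A_t=\begin{pmatrix}\mathsf b_t+\mathsf c_t\mathsf b_t^{-1}\mathsf c_t^*&\mathsf c_t\mathsf b_t^{-1}\\\mathsf b_t^{-1}\mathsf c_t^*&\mathsf b_t^{-1}\end{pmatrix}.
\]
Here \(\det Q_t>0\), and \(A_t\) is positive definite. Let \(z_t\) be the determinant of \(\omega_t^*\) on the \(+\) components. Since \(y_{2N}=-y_0\), we obtain
\[
\det D_M=\pm\Bigl(\prod_tz_t\det Q_t\Bigr)\det\bigl(1+A_0\omega_0\cdots A_{2N-1}\omega_{2N-1}\bigr).
\]
The sign does not depend on \(\theta\), and taking \(\theta=0\) shows that it is \(+\).

The reflection maps \(A_t,Q_t,\omega_t,z_t\) to \(A_{-t},Q_{-t},\omega_{-t-1}^*,\overline{z_{-t-1}}\). The product over \(t\) therefore has the form~\eqref{eq: cone}. Let \(W=A_0^{1/2}\omega_0A_1\cdots A_{N-1}\omega_{N-1}A_N^{1/2}\). By the Cauchy--Binet formula, the last determinant equals
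\[
\det\bigl(1+W(\theta)W(\vartheta\theta)^*\bigr)=\sum_{|I|=|I'|}\det W_{II'}(\theta)\,\overline{\det W_{II'}(\vartheta\theta)},
\]
where the sum is over all minors. This also has the form~\eqref{eq: cone}.
\end{proof}

\begin{lemma}\label{lemma: peierls}
If \(\beta_0\) and \(K_0\) are large enough and \(\kappa_0\) is small enough, then \(\nu\) satisfies~\eqref{eq: dilute} with \(b=1\) and \(\eta=Ce^{-c\beta}\).
\end{lemma}

\begin{proof}
We first show that, with \(\eta=Ce^{-c\beta}\),
\begin{equation}\label{eq: peierls}
\mu_N(\text{all sites of }X\text{ are defects})\leq\eta^{|X|},\qquad X\subseteq\Lambda_N.
\end{equation}

In (A), (B1), and (C), Lemma~\ref{lemma: rp} and Proposition~\ref{prop: chessboard} reduce this to the case \(X=\Lambda_N\), where we can compute with \(\nu_N\). Let \(\sigma=2^{-m}\min_{\pi/4\leq|t|\leq\pi}s_0(t)>0\). Each plaquette lies in \(2^{m-2}\) cubes. Hence, if all sites are defects, then \(\sum_ps_0(d\theta(p))\geq4\sigma|\Lambda_N|\). On the other hand, there is \(\delta>0\) such that this sum is at most \(\sigma|\Lambda_N|\) whenever \(|\theta(e)|\leq\delta\) for all \(e\). For large \(K_0\), \eqref{eq: stability} gives \(|V^N|\leq(C+\sigma\beta)|\Lambda_N|\). The probability in question is thus at most
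\[
\bigl((\pi/\delta)^me^{-4\sigma\beta+\sigma\beta+2(C+\sigma\beta)}\bigr)^{|\Lambda_N|}\leq(Ce^{-\sigma\beta})^{|\Lambda_N|}.
\]

In (B2), all factors of the weight have non-negative Fourier coefficients. Replacing \(d\theta\) by \(d\theta+\gamma\) in the plaquette factors, for a fixed 2-form \(\gamma\), multiplies each term in the character expansion of the partition function by a phase. Consequently,
\[
\E\exp\Bigl(\beta\sum_p\bigl(\cos(d\theta(p)+\gamma(p))-\cos d\theta(p)\bigr)\Bigr)\leq1.
\]
If \(p\) is bad, then one of the eight multiples of \(\pi/4\), used as \(\gamma(p)\), makes the summand at least \(c_0=\cos(\pi/8)-\cos(\pi/4)\). Hence \(n\) given plaquettes are all bad with probability at most \((8e^{-c_0\beta})^n\). There are at most \(C^{|X|}\) ways to choose one plaquette in the cube of each \(x\in X\), and every choice gives at least \(2^{2-m}|X|\) distinct plaquettes. This proves~\eqref{eq: peierls} also in this case.

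The bound~\eqref{eq: peierls} passes to \(\nu\), since the local marginals of \(\nu\) have densities. If the origin lies in a cluster of diameter at least \(\ell\), then it starts a self-avoiding path of defects with \(n=\lceil\ell/2\rceil\) steps. This has probability at most \(3^{mn}\eta^{n+1}\), which is at most \(\eta e^{-\ell}\) for large \(\beta\).
\end{proof}

\section{Proof of Theorems~\ref{theorem: main} and~\ref{theorem: criterion}}\label{sec: proof}

Throughout this section, \(\nu\) satisfies the assumptions of Theorem~\ref{theorem: criterion}. Constants may now depend on \(\nu\) and on the action, except that \(C_b\) depends only on \(m\) and \(b\).

\subsection{A key lemma for translation invariant kernels}

\begin{lemma}\label{lemma: key}
Let \(K(p,q)\) be a translation invariant function of pairs of plaquettes. Assume that, for all finitely supported 1-forms \(h\) and 3-forms \(g\),
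\begin{equation}\label{eq: two identities}
\sum_qK(p,q)\,dh(q)=dh(p)\qquad\text{and}\qquad\sum_p\partial g(p)\,K(p,q)=0.
\end{equation}
Then, for all integers \(R\geq4\), we have \(\Sigma_R\coloneqq\sum_{|p|=0}\sum_{R<|q|<2R}|K(p,q)|\geq1/10\).
\end{lemma}

\begin{proof}
Choose a \((2/R)\)-Lipschitz function \(\chi\colon\Z^m\to[0,1]\) with \(\chi(x)=1\) for \(|x|\leq R+1\) and \(\chi(x)=0\) for \(|x|\geq2R-1\). Let \(h_R\) equal \(x_1\chi(x)\) on the edge \((x,x+e_2)\), and let \(g_R\) equal \(-x_3\chi(x)\) on the 3-cell at \(x\) spanned by \(e_1,e_2,e_3\). Let both vanish on all other cells.

Each value of \(dh_R\) and \(\partial g_R\) is zero or, up to sign, an increment of \(x_j\chi(x)\) along one edge. Both forms are thus bounded by \(5\), and both vanish when \(|q|\geq2R\). When \(|q|\leq R\), both equal one on the plaquettes \(p_x\) and zero on all other plaquettes. Hence~\eqref{eq: two identities} and translation invariance give
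\[
\Bigl|1-\sum_{|x|\leq R}K(p_0,p_x)\Bigr|\leq5\Sigma_R,\qquad\Bigl|\sum_{|x|\leq R}K(p_x,p_0)\Bigr|\leq5\Sigma_R.
\]
Since \(K(p_x,p_0)=K(p_0,p_{-x})\), the two sums are equal, and so \(1\leq10\Sigma_R\).
\end{proof}

\subsection{The two fields and an error term}

We write \(D_h\) for the derivative in the direction of a finitely supported 1-form \(h\). Let \(V\) be a gauge invariant \(C^1\) function of the edges in a box \(B\). Then \((\nabla V,d\lambda)=0\) for all \(\lambda\), so \(\nabla V\) is a 1-cycle in \(B\). By Lemma~\ref{lemma: filling},
\begin{equation}\label{eq: polarization}
D_hV=(I_B\nabla V,dh).
\end{equation}
Let \(Y_{x,r}=I_{x+B_r}\nabla(V_r\circ\tau_x)\), and define
\[
H(q)\coloneqq\beta s_0'(d\theta(q))-\sum_{x,r}Y_{x,r}(q).
\]
Each \(Y_{x,r}\) is gauge invariant, is supported in \(x+B_r\), and is bounded by \(Cr^me^{-ar}\). Hence \(H\) is bounded and translation covariant. Let \(H_r\) be obtained by keeping only the terms with radius at most \(r\). Then \(H_r(q)\) depends only on \(d\theta\) within distance \(2r\) of \(q\), and
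\begin{equation}\label{eq: H local}
|H(q)-H_r(q)|\leq Ce^{-cr}.
\end{equation}

\begin{lemma}\label{lemma: H}
We have \(D_hS=(H,dh)\), \(\E[(H,dh)\mid\mathcal J]=0\), and \(\E[(H,dh)^2]\leq C\|dh\|^2\).
\end{lemma}

\begin{proof}
The first claim follows from~\eqref{eq: polarization}. Differentiating~\eqref{eq: gibbs} then gives
\begin{equation}\label{eq: parts}
\frac d{dt}\Big|_{t=0}\E\bigl[f(\theta+th)\bigr]=\E\bigl[f\,(H,dh)\bigr]
\end{equation}
for all bounded measurable \(f\). If \(f\) is \(\mathcal J\)-measurable, then \(f(\theta+th)=f(\theta)\), and this gives the second claim.

For the last claim, we take \(f=(H,dh)\) in~\eqref{eq: parts}, so that it remains to bound \(D_h(H,dh)\). The plaquette term contributes at most \(\beta\|s_0''\|_\infty\|dh\|^2\). Applying~\eqref{eq: polarization} to each of the gauge invariant functions \(Y_{x,r}(q)\), and then the Cauchy--Schwarz inequality, we get
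\[
|D_h(Y_{x,r},dh)|\leq Cr^{3m}e^{-ar}\sum_{q\subseteq x+B_r}dh(q)^2.
\]
The claim follows by summing over \(x\) and \(r\).
\end{proof}

We next construct \(F\). Any lift of \(d\theta\) to the real line has jumps. To be able to differentiate, we place the jumps at random. Let \(u(q)\) be i.i.d.\ random variables, independent of \(\theta\), with the \(C^1\) density
\[
\varrho(t)=\tfrac2\pi\cos^2(t)\,\mathbf 1(\pi/2\leq t\leq3\pi/2).
\]
Then \(\xi(q)\coloneqq-\varrho'(u(q))/\varrho(u(q))\) has mean zero and variance four. Let \(\varphi(q)\) be the representative of \(d\theta(q)\) in \((u(q)-2\pi,u(q)]\), and let \(J=d\varphi/2\pi\) be the \emph{monopole current}. This is a closed integer-valued 3-form with \(|J|\leq6\). If \(q\) is not bad, then \(\varphi(q)\) is the representative in \((-\pi/4,\pi/4)\), for every value of \(u(q)\). Since \(6\cdot\pi/4<2\pi\), every 3-cell in the support of \(J\) is based at a defect.

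Split the support of \(J\) into connected components, where cells at distance at most one are adjacent, and let \(J_i\) be the restrictions of \(J\) to these components. The faces of a 4-cell are pairwise adjacent, so each \(J_i\) is closed. The base points of a component lie in a single defect cluster, so almost surely all components are finite. Using~\eqref{eq: zeta}, we define
\[
\tilde F\coloneqq\varphi-2\pi\sum_i\zeta_{J_i},\qquad F\coloneqq\E[\tilde F\mid\theta].
\]
We define \(\tilde F_r\) and \(F_r\) in the same way, keeping only the components of diameter at most \(r\). Finally, we introduce the error term
\[
\mathcal E(p,q)\coloneqq\E\bigl[\tilde F(p)\,\xi(q)\bigr].
\]

\begin{lemma}\label{lemma: F}
The sum defining \(\tilde F\) is almost surely locally finite, and \(d\tilde F=dF=0\). The variable \(F_r(p)\) depends only on \(d\theta\) within distance \(r+3\) of \(p\), and
\[
|F_r(p)|\leq C(r+1)^m,\qquad\|F(p)-F_r(p)\|_2\leq Ce^{-cr},\qquad|\mathcal E(p,q)|\leq C_b\,\eta\,e^{-b\dist(p,q)/4}.
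\]
\end{lemma}

\begin{proof}
A component that contributes to \(\tilde F_r(p)\) lies within distance \(r+1\) of \(p\). Hence \(\tilde F_r(p)\) is determined by \(d\theta\) and \(u\) within distance \(r+3\) of \(p\). By~\eqref{eq: zeta}, it is bounded by \(C(r+1)^m\), where \(C\) depends only on \(m\).

Let \(L_p\) be the supremum of \(1+\diam\mathcal K\) over all defect clusters \(\mathcal K\) with \(\dist(p,\mathcal K)\leq1+\diam\mathcal K\), and let \(L_p=0\) if there are none. Then \(L_p\) depends only on \(\theta\), and by~\eqref{eq: dilute},
\begin{equation}\label{eq: L}
\nu(L_p>r)\leq\sum_{\ell\geq r}(2\ell+3)^m\eta e^{-b\ell}\leq C_b\,\eta\,e^{-br/2},\qquad r\geq0.
\end{equation}
A component that contributes at \(p\) lies over one of these clusters. Therefore \(\tilde F(p)=\tilde F_r(p)\) whenever \(r\geq L_p\), and in particular \(|\tilde F(p)|\leq C(L_p+1)^m\). Together with~\eqref{eq: L}, this proves local finiteness and the \(L^2\) bound. It also follows that \(d\tilde F=2\pi J-2\pi\sum_iJ_i=0\), and hence \(dF=0\).

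For the last bound, let \(r=\max(0,\dist(p,q)-4)\). On the event \(\{L_p\leq r\}\), the variable \(\tilde F(p)\) does not depend on \(u(q)\). Indeed, if \(r>0\), then \(\dist(p,q)>r+3\). If \(r=0\), then \(\tilde F(p)\) is the representative of \(d\theta(p)\) in \((-\pi/4,\pi/4)\). Since \(\xi(q)\) is centered and \(\E|\xi(q)|\leq2\), we obtain
\[
|\mathcal E(p,q)|\leq2C\,\E\bigl[(L_p+1)^m\mathbf 1(L_p>r)\bigr],
\]
and the claim follows from~\eqref{eq: L}.
\end{proof}

\begin{lemma}\label{lemma: ward}
The kernel \(K(p,q)\coloneqq\langle F(p);H(q)\rangle+\mathcal E(p,q)\) is translation invariant and satisfies~\eqref{eq: two identities}.
\end{lemma}

\begin{proof}
Translation invariance is clear from the construction. The second identity holds because \((\tilde F,\partial g)=(F,\partial g)=0\).

For the first identity, we shift \((\theta,u)\) to \((\theta+th,u+t\,dh)\). This replaces \(\varphi\) by \(\varphi+t\,dh\), and so it leaves \(J\) unchanged. Consequently,
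\[
\tilde F_r(p)(\theta+th,u+t\,dh)=\tilde F_r(p)(\theta,u)+t\,dh(p).
\]
Now take expectations, and use~\eqref{eq: gibbs} and a change of variables in \(u\). This gives
\[
\E\Bigl[e^{S(\theta)-S(\theta-th)}\int\tilde F_r(p)\prod_q\varrho\bigl(u(q)-t\,dh(q)\bigr)\,du(q)\Bigr]=\E[\tilde F_r(p)]+t\,dh(p),
\]
where \(q\) runs over a sufficiently large finite set. Since \(\tilde F_r(p)\) is bounded and \(\varrho\) is \(C^1\) with compact support, we can differentiate at \(t=0\). By Lemma~\ref{lemma: H}, the result is
\[
\E\bigl[\tilde F_r(p)\,(H+\xi,dh)\bigr]=dh(p).
\]
As \(r\to\infty\), we have \(\tilde F_r(p)\to\tilde F(p)\) in \(L^2\), so the same identity holds for \(\tilde F(p)\). Finally, \(H\) depends only on \(\theta\) and \(\E[(H,dh)\mid\mathcal J]=0\). Thus \(\E[\tilde F(p)(H,dh)]=\langle F(p);(H,dh)\rangle\), and the first identity follows.
\end{proof}

\subsection{Proof of the main results}

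\begin{proof}[Proof of Theorem~\ref{theorem: criterion}]
The locality of \(F\) and \(H\), and the identity \(dF=0\), are given by~\eqref{eq: H local} and Lemma~\ref{lemma: F}.

By Lemma~\ref{lemma: ward}, we can apply Lemma~\ref{lemma: key} to \(K\). By Lemma~\ref{lemma: F}, the contribution of \(\mathcal E\) to \(\Sigma_R\) tends to zero as \(R\to\infty\). This proves (ii).

The sum in (ii) has at most \(CR^m\) terms, so there are \(p\) and \(q\) with \(\dist(p,q)>R\) and \(|\langle F(p);H(q)\rangle|\geq cR^{-m}\). Let \(r=\lceil C'\log R\rceil\), \(X=F_r(p)\), and \(Y=H_r(q)\). If \(C'\) is large, then~\eqref{eq: H local} and Lemma~\ref{lemma: F} show that \(\langle X;Y\rangle\) differs from \(\langle F(p);H(q)\rangle\) by \(O(R^{-m-1})\). They also give the stated bounds on the supports and norms of \(X\) and \(Y\). This proves (iii).

For (i), assume that \(\eta\) is so small that, by Lemma~\ref{lemma: F}, the operator on \(\ell^2\) with kernel \(\mathcal E\) has norm at most \(1/2\). The 2-form \(\mathcal E\,dh\) is closed, since \(d\tilde F=0\). By the Fourier transform, every closed 2-form in \(\ell^2\) lies in the range of \(\Pi\). Hence Lemma~\ref{lemma: ward}, the Cauchy--Schwarz inequality, and Lemma~\ref{lemma: H} give
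\[
(\Pi f,dh-\mathcal E\,dh)=\langle(F,f);(H,dh)\rangle\leq C\langle(F,f);(F,f)\rangle^{1/2}\|dh\|.
\]
Let \(dh\to\Pi f\) in \(\ell^2\). The limit of the left-hand side is at least \(\|\Pi f\|^2/2\), and the first part of (i) follows.

Assume now, for a contradiction, that \(\sum_q|\langle F(p_0);F(q)\rangle|<\infty\). Then the Fourier transform \(\hat C(k)\) of \(x\mapsto\langle F(p_0);F(p_x)\rangle\) is continuous. Applying the first part of (i) to forms \(f\) that are supported on the plaquettes \(p_x\), we find that
\[
\hat C(k)\geq c\,\frac{\sin^2(k_1/2)+\sin^2(k_2/2)}{\sum_j\sin^2(k_j/2)},\qquad k\neq0.
\]
Letting \(k\to0\) along the first axis gives \(\hat C(0)\geq c\). On the other hand, with \(g_R\) as in the proof of Lemma~\ref{lemma: key}, we have \(\sum_q\partial g_R(q)\langle F(p_0);F(q)\rangle=0\). Letting \(R\to\infty\) and using dominated convergence gives \(\hat C(0)=0\). This contradiction completes the proof.
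\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem: main}]
By Proposition~\ref{prop: effective} and Lemma~\ref{lemma: peierls}, the measure \(\nu\) satisfies the assumptions of Theorem~\ref{theorem: criterion} with \(b=1\) and \(\eta=Ce^{-c\beta}\), where \(c\) and \(C\) do not depend on \(\beta\) or \(\kappa\). If \(\beta_0\) is large, then (i)--(iii) therefore hold for \(\nu\). These statements involve only the law of \(d\theta\), which is the same under \(\mu\).
\end{proof}

\end{document}
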